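\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tm}{t_{\rm mix}}
\DeclareMathOperator{\tr}{tr}

\title{Power Maps Modulo a Prime Typically Give Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an integer $d\ge2$ and a prime $p$, we consider the graph on $\F_p$ that joins $x$ to $x+1$ and to $x^d$, and the Markov chain that moves from $x$ to $x^d\pm1$. We prove that the graphs form an expander family once a set of primes of arbitrarily small density is removed. We also prove that the chains $x\mapsto x^3\pm1$ with $p\equiv2\pmod3$ and $x\mapsto x^2\pm1$ with $p\equiv3\pmod4$ have mixing time $\Theta(\log p)$ for almost all such primes. The earlier upper bound, for the lazy chains, was $p^{1+o(1)}$. The main step shows that expansion for most primes up to $X$ forces expansion for most primes up to $X^2$. It uses the recently established zero-free half-plane for Dedekind zeta functions.
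\end{abstract}

\section{Introduction}
Throughout, $d\ge2$ is a fixed integer and $\F_p$ is the field with $p$ elements. The density of a set of primes means its natural density among all primes. We study the following graph and chain.

\begin{definition}
The directed graph $G_p$ has vertex set $\F_p$ and edges $(x,x+1)$ and $(x,x^d)$ for $x\in\F_p$. For $A\subset\F_p$ let $\partial A$ be the set of edges with exactly one endpoint in $A$, and put
$$h(G_p)=\min_{0<|A|\le p/2}\frac{|\partial A|}{|A|}.$$
\end{definition}

\begin{definition}
The \emph{power walk} on $\F_p$ moves from $x$ to $x^d+1$ or to $x^d-1$ according to a fair coin. An odd prime $p$ is \emph{admissible} if $\gcd(d,\frac{p-1}2)=1$.
\end{definition}

A prime $p>3$ is admissible for $d=3$ exactly when $p\equiv2\pmod 3$, and for $d=2$ exactly when $p\equiv3\pmod4$.

If $x^d$ is replaced by $2x$, the graphs are not expanders. If it is replaced by $1/x$ they are, by Selberg's theorem. Both facts rest on an underlying linear group, and no such group is available for $x^d$. Whether $x+1$ and $x^3$ give expanders was asked in 2014 in \cite{MO}. Our first result is that they do for most primes.

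\begin{theorem}\label{thm:exp}
For every $\e>0$ there is $\delta=\delta(d,\e)>0$ such that the set of primes with $h(G_p)<\delta$ has upper density at most $\e$.
\end{theorem}

The order of the total variation mixing time $\tm(p)$ of the power walk was left open by Diaconis, He and Isaacs \cite{DHI} and by He \cite{He}. We determine it for almost all admissible primes.

\begin{theorem}\label{thm:mix}
There is a constant $C=C(d)$ such that
$$\log_2p-2\le\tm(p)\le C\log p$$
for all admissible primes outside a set of density zero.
\end{theorem}

The proofs use one result that is not classical: all Dedekind zeta functions are zero-free in a common half-plane $\Re s>\beta$ with $\beta<1$. This weak form of the generalized Riemann hypothesis is proved in the recent preprints \cite{CT,Liu}, and we quote it as Theorem \ref{thm:zero}. Our method averages over primes, and it does not decide either question for every prime.

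Section \ref{sec:perm} identifies the power walk with a permuted random walk and reviews earlier work. Section \ref{sec:long} reduces both theorems to a count of large singular values. Section \ref{sec:closed} estimates the number of closed walks on average over $p$. The induction on the size of $p$, and the proofs of Theorem \ref{thm:exp} and of the upper bound in Theorem \ref{thm:mix}, are in Section \ref{sec:ub}. The lower bound is in Section \ref{sec:lb}.

\section{Permuted walk induced by a power map}\label{sec:perm}
We write $\|\cdot\|$ for the norm of $\ell^2(\F_p)$ with counting measure, and for the corresponding operator norm. Define
$$\tau g(x)=g(x+1),\qquad Fg(x)=g(x^d),\qquad N=\tfrac12(\tau+\tau^{-1}).$$
Then $\|F\|\le\sqrt d$, and the transition operator of the power walk is $P=FN$.

Let $H$ be the space of all functions on $\F_p$ if $d$ is odd, and the space of even functions if $d$ is even. Let $H_0\subset H$ consist of the functions of mean zero.

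\begin{lemma}\label{lem:perm}
Let $p$ be admissible. Then $P$ maps every function into $H$, the operators $N$ and $F$ preserve $H$ and $H_0$, and $F$ is an isometry on $H$. The law $\pi$ of the walk after one step from a uniform point is stationary, and $\pi(y)\le2/p$ for all $y$.
\end{lemma}
\begin{proof}
Put $\sigma(x)=x^d$ for odd $d$ and $\sigma(x)=x^{d+(p-1)/2}$ for even $d$. In both cases the exponent is coprime to $p-1$. So $\sigma$ is a permutation with $\sigma(x)=\pm x^d$, and $Fg=g\circ\sigma$ for $g\in H$. For even $d$ the range of $F$ consists of even functions. This gives the claims about the operators.

By definition $\pi(g)$ is the mean of $Pg$. Since $P$ preserves means on $H$, we get $\pi(Pg)=\pi(g)$. Finally $x\mapsto x^d$ is at most two-to-one.
\end{proof}

For $d=2$ this stationary law was found in \cite{He}. We set
$$\tm(p)=\inf\{t:\ |P^t(x,A)-\pi(A)|<1/4\text{ for all }x\in\F_p,\ A\subset\F_p\}.$$

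Observed just after each application of the power map, and up to sign when $d$ is even, the walk goes from $y$ to $\sigma(y\pm1)$. Ganguly and Peres \cite{GP} proved that such a walk on an interval is an expander when $\sigma$ is uniformly random. They noted that a set which fails to expand in one step is made of long progressions of difference two. For expansion in two steps it is therefore enough that $\sigma$ carries no such set to another one, and they checked this by a union bound. Chatterjee and Diaconis \cite{CD} extended the argument to general chains and asked for explicit permutations.

Affine maps are well understood, although their speedup does not come from expansion; see \cite{CDG,EV,BV2}. For $x\mapsto1/x$, He, Pham and Xu \cite{HPX} obtained mixing time of order $\log p$ from expansion in ${\rm SL}_2(\F_p)$. For other nonlinear rational bijections, and for $x^2$ with $p\equiv3\pmod4$, He \cite{He} combined the reduction to progressions with exponential sums. He proved that the bottleneck ratio is at least $p^{-1/2-o(1)}$ and that the lazy walk mixes in $p^{1+o(1)}$ steps. His bounds hold for every prime. We know of no better published bound for $x^2$ or $x^3$, even along a sequence of primes.

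\section{Bottlenecks and long steps}\label{sec:long}
A union of long progressions is almost unchanged by a long translation. We use the observation of \cite{GP} in this form, because it lets us add randomness to a step without raising its algebraic degree.

\begin{definition}
For an integer $L\ge d$ put
$$T=\frac1{2L+1}\sum_{j=-L}^{L}\tau^{2j},\qquad B=B_L=TFT.$$
Let $R_L(p)$ be the number of singular values of $B$ on $\ell^2(\F_p)$ that are at least $1/(2d)$, counted with multiplicity.
\end{definition}

The operator $T$ is a self-adjoint contraction that preserves $H$ and $H_0$. Since $B\mathbf 1=\mathbf 1$, we always have $R_L(p)\ge1$. Let $\|g\|_*$ be the $\ell^2$ distance from $g$ to the constant functions.

\begin{lemma}\label{lem:contract}
If $R_L(p)=1$, then $\|Bg\|_*\le\frac1{2\sqrt d}\|g\|_*$ for every $g$.
\end{lemma}
\begin{proof}
Let $s_1\ge s_2$ be the two largest singular values of $B$, so that $s_1\le\sqrt d$ and $s_2\le1/(2d)$. In the exterior square we have $\|\mathbf 1\wedge g\|=\sqrt p\,\|g\|_*$. Also
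$$\|\mathbf 1\wedge Bg\|=\|B\mathbf 1\wedge Bg\|\le s_1s_2\|\mathbf 1\wedge g\|.\qedhere$$
\end{proof}

The next lemma is the spectral version of the two-step argument of \cite{GP}; compare \cite{CD}. Put
$$\rho_L=\Bigl(1-\frac1{100L^2}\Bigr)^{1/2}.$$

\begin{lemma}\label{lem:two}
Let $p$ be admissible and $g\in H$. If $\|BNg\|\le\frac12\|g\|$, then $\|P^2g\|\le\rho_L\|g\|$.
\end{lemma}
\begin{proof}
For any function $f$ let
$$\mathcal E(f)=\|f\|^2-\|Nf\|^2=\tfrac14\|\tau^2f-f\|^2.$$
Then $\mathcal E(Nf)\le\mathcal E(f)$ and $\|Tf-f\|\le2L\sqrt{\mathcal E(f)}$.

Assume $\|g\|=1$, and put $f=Ng$ and $\eta=(1-\|P^2g\|^2)^{1/2}$. As $F$ is an isometry on $H$, we have $\eta^2=\mathcal E(g)+\mathcal E(Ff)$. Hence $\|Ff\|=\|f\|\ge1-\eta$, and
$$\|Bf-Ff\|\le\|TF(Tf-f)\|+\|TFf-Ff\|\le4L\eta.$$
So $\frac12\ge\|Bf\|\ge1-5L\eta$, which gives $\eta\ge1/(10L)$.
\end{proof}

The following theorem takes the place of the union bound in \cite{GP}. It concerns all primes, admissible or not.

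\begin{theorem}\label{thm:count}
For every $\e>0$ there is $L_0=L_0(d,\e)$ such that for each $L\ge L_0$,
$$\limsup_{Y\to\infty}\frac{\log Y}{Y}\sum_{p\le Y}\bigl(R_L(p)-1\bigr)\le\e.$$
\end{theorem}

Its proof is in Section \ref{sec:ub}. From here on $C$ denotes a constant that depends only on $d$ and may change between occurrences.

\section{Counting closed walks}\label{sec:closed}
A \emph{word} of length $k\ge1$ is a vector $w=(u_1,v_1,\dots,u_k,v_k)$ of integers in $[-4L,4L]$. For a field $\Bbbk$ let $Z_w(\Bbbk)$ be the set of solutions in $\Bbbk^k$ of
\begin{equation}\label{eq:sys}
x_{i+1}^d=(x_i+u_i)^d+v_i\quad(1\le i\le k),\qquad x_{k+1}=x_1.
\end{equation}
In a \emph{random word} the $2k$ letters are independent copies of $2j+2j'$, where $j,j'$ are independent and uniform on $\{-L,\dots,L\}$. A letter takes each value with probability at most $1/L$. This remains true modulo any prime $p>2L$.

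The $(x,x')$ entry of $T^2FT^2F^*$ is the probability that $(x+u_1)^d+v_1=(x')^d$ in $\F_p$. Therefore
\begin{equation}\label{eq:trace}
\tr\bigl((BB^*)^k\bigr)=\tr\bigl((T^2FT^2F^*)^k\bigr)=\E\,|Z_w(\F_p)|.
\end{equation}

Let $\Bbbk$ be algebraically closed, with $d\ne0$ in $\Bbbk$. We call $w$ \emph{degenerate over} $\Bbbk$ if $Z_w(\Bbbk)$ is infinite. If it is not, then $|Z_w(\Bbbk)|\le d^k$ by B\'ezout's inequality. In any field, each value of $x_1$ belongs to at most $d^{k-1}$ solutions.

We eliminate $x_2,\dots,x_k$ as follows. Start with $g_k(t,z)=(z+u_k)^d+v_k-t^d$. Given $g_{j+1}$, the product $\prod_{\zeta^d=1}g_{j+1}(t,\zeta z)$ lies in $\Z[t,z^d]$. Substitute $(z+u_j)^d+v_j$ for $z^d$ in it, and call the result $g_j$. Finally put $\Phi_w(t)=g_1(t,t)$.

For $\alpha\in\Bbbk$, the value $\Phi_w(\alpha)$ is the product of $g_k(\alpha,x_k)$ over all solutions of the first $k-1$ equations with $x_1=\alpha$, taken with multiplicity. Thus the roots of $\Phi_w$ in $\Bbbk$ are exactly the first coordinates of the points of $Z_w(\Bbbk)$. In particular, $w$ is degenerate over $\Bbbk$ if and only if $\Phi_w=0$ in $\Bbbk[t]$.

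Write $|g|_1$ for the sum of the absolute values of the coefficients of a polynomial $g$. We have $\deg g_j\le d^{k-j+1}$ and $|g_j|_1\le|g_{j+1}|_1^d\,L^{C\deg g_{j+1}}$. By induction,
\begin{equation}\label{eq:height}
\deg\Phi_w\le d^k,\qquad|\Phi_w|_1\le L^{Ckd^k}.
\end{equation}

\subsection{Degenerate words}
Let $\Omega$ be the set of elements of an algebraic closure of $\Bbbk(t)$ that do not lie in $\Bbbk$. It has two partitions, one into the sets $\{y+v:v\in\Bbbk\}$ and one into the sets $\{(x+u)^d:u\in\Bbbk\}$. The second family is a partition because such a set is unchanged when $x$ is multiplied by a $d$th root of unity.

Let $\mathcal T$ be the bipartite multigraph whose vertices are the classes of the two partitions, and in which each $y\in\Omega$ is an edge joining its two classes. The next lemma is a version, for all branches of the $d$th root, of the freeness theorems of White \cite{Wh} and Cohen \cite{Co}. We also need it in positive characteristic, so we give a proof.

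\begin{lemma}\label{lem:forest}
The graph $\mathcal T$ is a forest.
\end{lemma}
\begin{proof}
A cycle of length $2m\ge2$ gives $y_0,\dots,y_m,x_1,\dots,x_m\in\Omega$ and nonzero $u_j,v_j\in\Bbbk$ with
$$x_j^d=y_{j-1}+v_j,\qquad y_j=(x_j+u_j)^d\quad(1\le j\le m),\qquad y_m=y_0.$$
Consider the function fields $E_0=\Bbbk(y_0)$ and $E_j=E_{j-1}(x_j)$. We claim that for every nonzero $a\in\Bbbk$, the function $y_j-a$ has a simple zero at some place of $E_j$.

This holds for $j=0$. Assume it for $j-1$. Then $y_{j-1}+v_j$ has a simple zero, so $[E_j:E_{j-1}]=d$ by Eisenstein's criterion. Let $a\ne0$. The equation $(\xi+u_j)^d=a$ has $d$ simple roots, with sum $-du_j\neq0$. The roots of $\xi^d=v_j$ have sum zero. Hence some root $\xi$ of the first equation has $b:=\xi^d-v_j\ne0$.

Choose a place of $E_{j-1}$ at which $y_{j-1}-b=x_j^d-\xi^d$ has a simple zero. If $\xi\ne0$, this place splits completely in $E_j$, and $x_j$ takes the value $\xi$ at one of the places above it. If $\xi=0$, it is totally ramified and $x_j$ is a uniformizer above it. In both cases $x_j-\xi$ has a simple zero in $E_j$. Since $\xi$ is a simple root, $y_j-a$ has a simple zero at the same place. This proves the claim, and shows that every extension $E_j/E_{j-1}$ has degree $d$.

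Thus $1,x_m,\dots,x_m^{d-1}$ is a basis of $E_m$ over $E_{m-1}$. The coefficient of $x_m^{d-1}$ in $y_m$ is $du_m\ne0$. So $y_m\notin E_{m-1}$, which contradicts $y_m=y_0$.
\end{proof}

\begin{lemma}\label{lem:deg}
Let $\Bbbk=\overline\Q$, or $\Bbbk=\overline\F_p$ with $p>2L$. A random word of length $k$ is degenerate over $\Bbbk$ with probability at most $(4d/L)^k$.
\end{lemma}
\begin{proof}
If $w$ is degenerate then $\Phi_w=0$ in $\Bbbk[t]$, so \eqref{eq:sys} has a solution in $\Omega^k$ with $x_1=t$. Number the $d$th roots of each element of $\Omega$, and fix one of the $d^k$ sequences of $k$ such numbers. Put $x_1=t$ and $y_i=(x_i+u_i)^d$, and let $x_{i+1}$ be the prescribed root of $y_i+v_i$. It suffices to show that $x_{k+1}=t$ with probability at most $(4/L)^k$.

The edges $y_1,\ y_1+v_1,\ \dots,\ y_k,\ y_k+v_k$ form a walk of length $2k$ in $\mathcal T$ from the vertex $o=\{(t+u)^d:u\in\Bbbk\}$. If $x_{k+1}=t$, the walk ends at $o$. By Lemma \ref{lem:forest}, exactly $k$ of its steps then go towards $o$.

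Each step is determined by the past and one new letter. Different values of this letter in $\Bbbk$ give different edges, because $x_i$ is transcendental over $\Bbbk$ and $d\ne0$. At most one edge at a vertex leads towards $o$. So the probability in question is at most $\binom{2k}kL^{-k}$.
\end{proof}

\subsection{Averaging over primes}
If $w$ is not degenerate over $\overline\Q$, let $c(w)$ be the number of Galois orbits in $Z_w(\overline\Q)$. Otherwise put $c(w)=0$. For a random word of length $k$ let
$$b_k=\E\,c(w).$$
This number depends on $d$, $k$ and $L$, but involves no prime.

For a number field $K$ let $n_K$ be its degree, $D_K$ the absolute value of its discriminant, and $r_K(p)$ the number of its prime ideals of norm $p$.

\begin{lemma}\label{lem:red}
Suppose that $w$ is not degenerate over $\overline\Q$. Choose a point in each Galois orbit of $Z_w(\overline\Q)$, and let $K_1,\dots,K_{c(w)}$ be the fields generated by these points. Then $\sum_jn_{K_j}\le d^k$ and $\log D_{K_j}\le C^k\log L$. Moreover there is a nonzero integer $\Delta_w$ with $\log|\Delta_w|\le C^k\log L$ such that
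$$|Z_w(\F_p)|=\sum_jr_{K_j}(p)\qquad\text{for all }p\nmid\Delta_w.$$
\end{lemma}
\begin{proof}
The sum of the degrees is $|Z_w(\overline\Q)|\le d^k$. Let $\Psi\ne0$ be the product of the polynomials $\Phi_{w'}$ over the $k$ cyclic shifts $w'$ of the sequence of pairs $(u_i,v_i)$. Every coordinate of a solution of \eqref{eq:sys}, over $\overline\Q$ or over $\overline\F_p$ with $p\nmid d$, is a root of $\Psi$.

Let $a$ be the leading coefficient of $\Psi$. For each complex root $\alpha$, the number $a\alpha$ is an algebraic integer of modulus at most $|\Psi|_1$. Let $\Delta_w$ be $da$ times the product of the nonzero terms in the list
$$a(\alpha'-\alpha),\qquad a^d\bigl((\alpha')^d-(\alpha+u_i)^d-v_i\bigr),$$
where $\alpha,\alpha'$ run over the roots of $\Psi$ and $1\le i\le k$. These terms are algebraic integers and the Galois group permutes them. So $\Delta_w$ is a nonzero integer, and \eqref{eq:height} gives the bound on its size.

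Let $p\nmid\Delta_w$, and fix a prime above $p$ in the splitting field of $\Psi$. Reduction modulo this prime is a bijection from the set of roots of $\Psi$ in $\overline\Q$ to its set of roots in $\overline\F_p$. In particular inertia acts trivially on the roots, so $p$ is unramified. By the choice of $\Delta_w$, a tuple of roots satisfies \eqref{eq:sys} if and only if its reduction does. Thus $|Z_w(\F_p)|$ is the number of points of $Z_w(\overline\Q)$ fixed by the Frobenius element, which is $\sum_jr_{K_j}(p)$.

Finally, the exponent of any prime in $D_K$ is at most $n_K(1+\log_2n_K)$, by the usual bound on the different \cite[III.2.6]{Ne}. Only primes dividing $\Delta_w$ ramify in $K_j$, and the bound on $D_{K_j}$ follows.
\end{proof}

We now quote the analytic input. It was proved by Cureton and Thorner \cite{CT} with $\beta=31/32$, building on \cite{OAI}; see also the main theorem of Liu \cite{Liu}.

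\begin{theorem}[\cite{CT,Liu}]\label{thm:zero}
There is an absolute constant $\beta\in[\frac12,1)$ such that, for every number field $K$, the Dedekind zeta function $\zeta_K$ has no zero with $\Re s>\beta$.
\end{theorem}

Put $\kappa=(1-\beta)/2\le1/4$. For $X\ge2$ we give the prime $p$ the weight
$$\omega_X(p)=\frac{2\log p}X\Bigl(1-\frac pX\Bigr)_+.$$
The following consequence is routine; see \cite{FSW} for a Chebotarev version.

\begin{lemma}\label{lem:pit}
For every number field $K$ and every $X\ge2$,
$$\sum_p\omega_X(p)\,r_K(p)=1+O\bigl(X^{-\kappa}(n_K+\log D_K)\bigr),$$
with an absolute implied constant. In particular $\sum_p\omega_X(p)=1+O(X^{-\kappa})$.
\end{lemma}
\begin{proof}
With $\Lambda_K$ the von Mangoldt function of $K$, Mellin inversion gives
$$\sum_{\mathfrak a}\Lambda_K(\mathfrak a)\Bigl(1-\frac{{\rm N}\mathfrak a}X\Bigr)_+=\frac1{2\pi i}\int_{\Re s=2}-\frac{\zeta_K'}{\zeta_K}(s)\frac{X^s\,ds}{s(s+1)}.$$
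Let $\frac12\le\Re s\le2$ and $\ell(s)=\log D_K+n_K\log(2+|\Im s|)$. There are $O(\ell(s))$ nontrivial zeros $z$ with $|\Im z-\Im s|\le1$. Up to an error $O(\ell(s))$, the function $\zeta_K'/\zeta_K(s)+1/(s-1)$ equals the sum of $1/(s-z)$ over these zeros \cite[Section 5]{LO}. By Theorem \ref{thm:zero} it is therefore $O(\ell(s))$ when $\Re s\ge1-\kappa$.

Moving the contour to $\Re s=1-\kappa$ gives $X/2+O(X^{1-\kappa}(n_K+\log D_K))$. The ideals whose norm is not a prime contribute $O(n_K\sqrt X\log X)$ to the left side.
\end{proof}

\begin{lemma}\label{lem:mom}
For all $k\ge1$, $L\ge d$ and $X\ge L^4$,
$$\Bigl|\sum_p\omega_X(p)\tr\bigl((BB^*)^k\bigr)-b_k\Bigr|\le C^k\bigl(XL^{-k}+X^{-\kappa}\log L\bigr).$$
\end{lemma}
\begin{proof}
Put $z_w(p)=\sum_jr_{K_j}(p)$ if $w$ is not degenerate over $\overline\Q$, and $z_w(p)=0$ otherwise. Then $0\le z_w(p)\le d^k$. By Lemmas \ref{lem:red} and \ref{lem:pit}, for every word,
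$$\Bigl|\sum_p\omega_X(p)z_w(p)-c(w)\Bigr|\le C^kX^{-\kappa}\log L.$$
In view of \eqref{eq:trace}, it remains to bound $\sum_p\omega_X(p)\,\E\bigl||Z_w(\F_p)|-z_w(p)\bigr|$. The difference inside the expectation is always at most $pd^k$. There are three contributions.
\begin{enumerate}
\item The primes $p\le2L$ contribute at most $Cd^kL^2X^{-1}\log L$.
\item The pairs $(p,w)$ with $p>2L$ and $w$ degenerate over $\overline\Q$ or $\overline\F_p$ contribute at most $CXd^k(4d/L)^k$, by Lemma \ref{lem:deg}.
\item For all other pairs the difference is at most $d^k$, and it vanishes unless $p\mid\Delta_w$. As $\sum_{p\mid\Delta_w}\omega_X(p)\le2X^{-1}\log|\Delta_w|$, they contribute at most $C^kX^{-1}\log L$.
\end{enumerate}
Each of these is within the stated bound.
\end{proof}

We can evaluate $b_k$ directly only when $L$ is large in terms of $k$.

\begin{lemma}\label{lem:base}
For each fixed $k$ we have $b_k\to1$ as $L\to\infty$.
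\end{lemma}
\begin{proof}
The set $Z_w$ is the fibre over $w$ of the map $\mathbb A^{2k}\to\mathbb A^{2k}$ that sends $(x,u)$ to $(u,v)$, where $v_i=x_{i+1}^d-(x_i+u_i)^d$. Its Jacobian determinant is
$$\pm d^k\Bigl(\prod_ix_i^{d-1}-\prod_i(x_i+u_i)^{d-1}\Bigr),$$
which is a nonzero polynomial. So $\Q(x,u)$ is a finite field extension of the rational function field $\Q(u,v)$. Let $M(u,v;z)$ be the minimal polynomial of a primitive element. For rational $w$ outside a fixed hypersurface, $Z_w(\overline\Q)$ is in Galois-equivariant bijection with the roots of $M(w;z)$.

Hilbert's irreducibility theorem, in its density form \cite[Chapters 9 and 13]{Se}, says that $M(w;z)$ is defined and irreducible over $\Q$ for all but $o(L^{2k})$ integer points $w\in[-4L,4L]^{2k}$. The hypersurface contains $O(L^{2k-1})$ such points. Each word has probability at most $L^{-2k}$, so $c(w)=1$ with probability $1-o(1)$. Since $0\le c(w)\le d^k$, the lemma follows.
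\end{proof}

\section{Expansion and upper bound on the mixing time}\label{sec:ub}

\begin{remark}
Here is the idea behind Theorem \ref{thm:count}. Lemma \ref{lem:mom} is useful when $X$ lies roughly between $C^k$ and $L^k$. For large $L$ this range contains both some $X$ and its square. The unknown number $b_k$ then describes the primes of size $X$ and those of size $X^2$ at once. At the smaller size, positivity of $BB^*$ lets us control long words by words half as long. So we alternately double the length and square $X$, starting from Lemma \ref{lem:base}.

Bounding eigenvalues by counting fixed points of random words goes back to Broder and Shamir \cite{BS}. Breuillard and Varj\'u \cite{BV1,BV2} used the prime ideal theorem to pass between mixing modulo $p$ and irreducibility over $\Q$; see also \cite{BG}. The induction below feeds the two directions into each other. We use general test polynomials in place of powers, as is done for random graphs in \cite{CGTV}.
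\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The eigenvalues of $M_p=BB^*/d$ lie in $[0,1]$, and $R_L(p)$ counts those that are at least $\lambda=1/(4d^3)$. For a polynomial $q(z)=\sum_{k\ge1}a_kz^k$ put
$$S_X(q)=\sum_p\omega_X(p)\tr q(M_p),\qquad S(q)=\sum_ka_kd^{-k}b_k.$$

We first construct the test polynomials. Let $J=2/\lambda=8d^3$ and
$$\varphi_n(z)=\sum_{j=n}^{Jn}\binom{Jn}jz^j(1-z)^{Jn-j}.$$
Then $|\varphi_n|_1\le3^{Jn}$. For $z\in[0,1]$, the value $\varphi_n(z)$ is the probability that a ${\rm Binomial}(Jn,z)$ variable is at least $n$. If $z\ge\lambda$ the mean is at least $2n$, so Chebyshev's inequality gives $\varphi_n(z)\ge1-2/n$.

Fix an integer $m\ge8/\kappa$. For $n\in\{m,2m,4m,\dots\}$ let $q_n=\varphi_m\varphi_{2m}\varphi_{4m}\cdots\varphi_n$. These polynomials have the following properties.
\begin{itemize}
\item[(a)] Only powers $z^k$ with $n\le k\le2Jn$ occur in $q_n$, and $|q_n|_1\le3^{2Jn}$.
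\item[(b)] $0\le q_{2n}\le q_n\le1$ on $[0,1]$.
\item[(c)] $q_n\ge1-4/m$ on $[\lambda,1]$.
\end{itemize}

Suppose that $L^{n/4}\le X\le L^{n/2}$. Then $X\ge L^4$, and Lemma \ref{lem:mom} together with (a) gives
$$|S_X(q_n)-S(q_n)|\le C^n\bigl(L^{-n/2}+L^{-\kappa n/4}\log L\bigr)\le2\bigl(CL^{-\kappa/8}\bigr)^n.$$
The last step uses $\kappa n/8\ge1$. The constant $C$ does not depend on $n$, $m$ or $L$. So if $L$ is large in terms of $d$, then for all our $n$,
\begin{equation}\label{eq:window}
|S_X(q_n)-S(q_n)|\le2^{-n}\qquad\text{whenever }L^{n/4}\le X\le L^{n/2}.
\end{equation}

The point $X=L^{n/2}$ lies in the range of \eqref{eq:window} for both $n$ and $2n$. Using (b) at this point, we obtain
$$S(q_{2n})\le S_X(q_{2n})+2^{-2n}\le S_X(q_n)+2^{-2n}\le S(q_n)+2^{1-n}.$$
By induction, $S(q_n)\le S(q_m)+2^{2-m}$ for all $n$.

The polynomial $q_m$ does not depend on $L$. By Lemma \ref{lem:base}, $S(q_m)\to q_m(1/d)\le1$ as $L\to\infty$. We may therefore also assume that $S(q_m)\le1+2^{-m}$.

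Now let $X\ge L^{m/4}$ be arbitrary, and choose $n$ with $L^{n/4}\le X\le L^{n/2}$. By (b), (c) and \eqref{eq:window},
$$\Bigl(1-\frac4m\Bigr)\sum_p\omega_X(p)R_L(p)\le S_X(q_n)\le S(q_n)+2^{-m}\le1+2^{3-m}.$$
The total weight tends to one. Hence, taking $m$ large in terms of $\e$ and then $L$ large in terms of $m$ and $d$, we get
$$\limsup_{X\to\infty}\sum_p\omega_X(p)\bigl(R_L(p)-1\bigr)\le\frac\e6.$$

It remains to remove the weights. All terms in the sum are nonnegative, and $\omega_{2Y}(p)\ge\frac{\log Y}{6Y}$ for $Y^{1/3}<p\le Y$. Since $R_L(p)\le p$, the primes $p\le Y^{1/3}$ contribute at most $Y^{2/3}$ to $\sum_{p\le Y}(R_L(p)-1)$. The theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}
Take $L=L_0(d,\e)$. By Theorem \ref{thm:count}, $R_L(p)=1$ outside a set of primes of upper density at most $\e$. Fix such a prime. Let $0<|A|\le p/2$ and $g=\mathbf 1_A$. Then
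$$\|g\|_*^2\ge|A|/2,\qquad\|\tau g-g\|^2+\|Fg-g\|^2=|\partial A|.$$
Since $\|Tg-g\|\le2L\|\tau g-g\|$, we have
$$\|Bg-g\|\le\|TF(Tg-g)\|+\|T(Fg-g)\|+\|Tg-g\|\le5L\sqrt{d\,|\partial A|}.$$
On the other hand, Lemma \ref{lem:contract} gives $\|Bg-g\|\ge\|g\|_*-\|Bg\|_*\ge\frac12\|g\|_*$. Therefore $h(G_p)\ge1/(200\,dL^2)$.\qed

\medskip
For the same primes we can analyse the walk with wider noise, even when the power map is far from a permutation.

\begin{corollary}\label{cor:wide}
Let $L\ge L_0(d,\e)$, and consider the chain on $\F_p$ that moves from $x$ to $x^d+2j$, with $j$ uniform on $\{-L,\dots,L\}$. For all primes outside a set of upper density at most $\e$, it has a unique stationary law and mixing time at most $\log_2p+6$.
\end{corollary}
\begin{proof}
The two-step operator is $FTFT=FB$. We have $\|Fg\|_*\le\sqrt d\,\|g\|_*$, because $F$ fixes constants. So if $R_L(p)=1$, Lemma \ref{lem:contract} gives $\|FBg\|_*\le\frac12\|g\|_*$. As $\|\mathbf 1_A\|_*\le\sqrt p/2$, any two values of $(FB)^t\mathbf 1_A$ differ by at most $2^{-t}\sqrt p$.
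\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{thm:mix}}
The spectral gap alone would give a constant that depends on the density of the discarded primes. To avoid this we show that a bounded number of slow directions has little effect on total variation. We write $\|\cdot\|_\infty$ for the operator norm induced by the supremum norm.

\begin{lemma}\label{lem:rank}
Let $0<\rho\le s<1$ and $R\ge1$. Let $Q$ be an operator on a space of complex functions on $\F_p$, with $\|Q\|\le s$ and $\|Q\|_\infty\le1$. Suppose that $\|Qg\|\le\rho\|g\|$ on a subspace of codimension at most $R$. Then
$$\|Q^t\|_\infty=O\bigl(\sqrt p\,\rho^{t/4}+s^{t/4}\bigr),$$
where the implied constant depends only on $\rho$, $s$ and $R$.
\end{lemma}
\begin{proof}
All implied constants below depend only on $\rho,s,R$. Let $Q_1$ be the orthogonal projection onto the given subspace followed by $Q$, and let $Q_2=Q-Q_1$. Then $\|Q_1\|\le\rho$, $\|Q_2\|\le1$, and $Q_2$ has rank at most $R$. For $|z|\le\rho^{-1/2}$ define the holomorphic functions
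\begin{gather*}
U(z)=I-z(I-zQ_1)^{-1}Q_2,\qquad D(z)=\det U(z),\\
W(z)={\rm adj}(U(z))\,(I-zQ_1)^{-1}.
\end{gather*}
At most $2R$ singular values of $U(z)$ differ from one, and all of them are $O(1)$. Hence $|D(z)|$ and $\|W(z)\|$ are $O(1)$ on this disc.

Note that $(I-zQ_1)U(z)=I-zQ$. On the smaller disc $|z|\le s^{-1/2}$ this gives
$$W(z)=D(z)(I-zQ)^{-1},\qquad\frac1{D(z)}=\det\bigl(I+z(I-zQ)^{-1}Q_2\bigr)=O(1).$$
Let $D_j$, $W_j$ and $e_j$ be the Taylor coefficients of $D$, $W$ and $1/D$. By Cauchy's estimates, $|D_j|$ and $\|W_j\|$ are $O(\rho^{j/2})$, and $|e_j|=O(s^{j/2})$.

It follows that $\|W_j\|_\infty=O(\sqrt p\,\rho^{j/2})$. We also have $\|W_j\|_\infty=O(1)$, since $W_j=\sum_{i\le j}D_iQ^{j-i}$. Now $Q^t=\sum_{j\le t}e_jW_{t-j}$. Use the first bound on $W_{t-j}$ when $j\le t/2$ and the second when $j>t/2$.
\end{proof}

Fix $L_1=L_0(d,1)$ and $\rho=\rho_{L_1}$. These depend only on $d$. For each prime put
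$$t=\Bigl\lceil\frac{4\log p}{\log(1/\rho)}\Bigr\rceil.$$
We show that the admissible primes with $\tm(p)>2t+1$ have density zero.

Let $\e>0$, $R=1+1/\e$ and $L=\max\{L_1,L_0(d,\e)\}$. By Theorem \ref{thm:count} and Markov's inequality, outside a set of primes of upper density at most $2\e$ we have
$$R_{L_1}(p)\le R\qquad\text{and}\qquad R_L(p)=1.$$
Let $p$ be an admissible prime with these two properties. Let $Q$ be the restriction of $P^2$ to $H_0$, so that $\|Q\|_\infty\le1$.

For $g\in H_0$ the function $B_LNg$ has mean zero, so $\|B_LNg\|\le\frac12\|g\|$ by Lemma \ref{lem:contract}. Lemma \ref{lem:two} then gives $\|Q\|\le s:=\rho_L$.

Next consider the $g\in H_0$ for which $Ng$ is orthogonal to the right singular vectors of $B_{L_1}$ with singular value at least $1/(2d)$. They form a subspace of codimension at most $R$. On it $\|B_{L_1}Ng\|\le\frac12\|g\|$, so $\|Qg\|\le\rho\|g\|$ by Lemma \ref{lem:two}.

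Thus Lemma \ref{lem:rank} applies, and $\|Q^t\|_\infty=O(p^{-1/2}+s^{t/4})$ with a constant independent of $p$. This is less than $1/4$ once $p$ is large in terms of $\e$ and $d$. For $A\subset\F_p$, the function $P\mathbf 1_A-\pi(A)$ lies in $H_0$ and is bounded by one. Hence
$$|P^{2t+1}(x,A)-\pi(A)|\le\|Q^t\|_\infty<\tfrac14\qquad\text{for all }x.$$
So the admissible primes with $\tm(p)>2t+1$ have upper density at most $2\e$. This set does not depend on $\e$, and therefore its density is zero.\qed

\section{Lower bound on the mixing time}\label{sec:lb}
The lower bound in Theorem \ref{thm:mix} is the usual counting bound, and it holds for every admissible prime. After $t$ steps from a fixed point the walk lies in a set $A$ of at most $2^t$ points. By Lemma \ref{lem:perm}, $\pi(A)\le2^{t+1}/p$. At $t=\tm(p)$ we need $\pi(A)>3/4$, so $\tm(p)\ge\log_2p-2$. This completes the proof of Theorem \ref{thm:mix}.

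\begin{remark}
Two questions remain open. In Theorem \ref{thm:exp} the constant $\delta$ depends on $\e$, and we have not shown that one $\delta$ works for all primes, or even for a set of density one. Also, Theorem \ref{thm:mix} does not cover $x\mapsto x^2\pm1$ with $p\equiv1\pmod4$, because Lemma \ref{lem:two} needs $F$ to be an isometry. For those primes our mixing bound requires the wider noise of Corollary \ref{cor:wide}.
\end{remark}

\end{document}
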